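# Orbit intersections and decompositions of iterates of arbitrary rational functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two complex rational functions of degree at least two that have orbits with infinite intersection have a common iterate. We also prove that if $f$ is not a power, Chebyshev or Lattès map, then all decompositions of its iterates are induced by decompositions of one iterate $f^N$, with $N$ depending only on $\deg f$. These statements were known for polynomials and for tame rational functions, and were conjectured in general by Pakovich. Both are obtained from a criterion for the invariance of a curve in $\mathbb P^1\times\mathbb P^1$ in terms of the genera of its iterated preimages.

## 1. Introduction

All rational functions are complex and nonconstant. We write $f^n$ for the $n$-th iterate and $O_f(x)=\{f^n(x):n\ge0\}$. A function of degree $d\ge2$ is *special* if it is a Lattès map or is conjugate to $z^{\pm d}$ or $\pm T_d$, where $T_d$ is the Chebyshev polynomial.

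A *curve* in $(\mathbb P^1)^n$ means a closed irreducible curve on which no coordinate is constant. Its *genus* is its geometric genus, and its *degree* is the largest degree of a coordinate projection.

### Previous results

Ghioca, Tucker and Zieve [GTZ1, GTZ2] proved that two polynomials of degree at least two having orbits with infinite intersection have a common iterate. An essential ingredient is the theorem of Zieve and Müller [ZM] that the decompositions of all iterates of a non-special polynomial come from those of a bounded iterate.

Pakovich [P2, Introduction] conjectured that both theorems hold for rational functions. The best previous results are the following.

* Both theorems hold for *tame* functions [P2, Theorems 1.1, 1.2]. Here $f$ is tame if $f(x)=f(y)$ has no component of genus at most one other than the diagonal. This excludes, for example, every function with a right factor of degree two or three.
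* The orbit theorem holds if one of the functions is special. In general, the two degrees must have the same prime divisors [P2, Theorems 1.5, 1.6].
* The iterates of a general function of any degree $d\ge2$ have only the obvious decompositions [P1, P4].
* Xie, Yang and Zheng [XYZ] proved the dynamical Mordell–Lang conjecture for split maps of an affine curve times a projective curve over $\overline{\mathbb Q}$. A recent preprint of Y. Zhang [Zh] treats split maps of arbitrary products of curves over $\mathbb C$ by a $p$-adic method.

The last two results concern the points $(f^n(x),g^n(y))$, with a single time parameter. The orbit intersection problem has two independent time parameters.

### New results

We prove both conjectures.

**Theorem A.** *Let $f,g$ have degree at least two. If $O_f(x)\cap O_g(y)$ is infinite for some $x,y\in\mathbb P^1(\mathbb C)$, then $f^a=g^b$ for some $a,b\ge1$.*

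*More generally, let $f_1,\dots,f_n$ have degree at least two. If a curve $C\subset(\mathbb P^1)^n$ contains infinitely many points of $O_{f_1}(z_1)\times\dots\times O_{f_n}(z_n)$, then $(f_1^{a_1},\dots,f_n^{a_n})(C)=C$ for some $a_1,\dots,a_n\ge1$.*

**Theorem B.** *For each $d\ge2$ there is $N$ with the following property. Let $f$ be non-special of degree $d$, and let $f^n=U\circ V$ with $n\ge N$. Then*
$$U=f^i\circ U',\qquad V=V'\circ f^j,\qquad U'\circ V'=f^N$$
*for some rational functions $U',V'$ and some $i,j\ge0$.*

The geometric result behind them is the following.

**Theorem C.** *For each $D\ge2$ there is $N=N(D)$ with the following property. Let $f,g$ have degrees between $2$ and $D$, with $f$ non-special, and let $C\subset\mathbb P^1\times\mathbb P^1$ be a curve of degree at most $D$. If $(f^N,g^N)^{-1}(C)$ has a component of genus at most $D$, then $(f^a,g^b)(C)=C$ for some $1\le a,b\le N$.*

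For non-special $f$ this gives more than Theorem A, since orbits can be replaced by the value sets of one fixed iterate.

**Corollary D.** *Let $f,g,C,N$ be as in Theorem C, and let $K\subset\mathbb C$ be a finitely generated field over which $f,g$ are defined. Suppose that $(f^a,g^b)(C)\neq C$ for all $1\le a,b\le N$. Then*
$$C\cap\bigl(f^N(\mathbb P^1(K))\times g^N(\mathbb P^1(K))\bigr)$$
*is finite, and $|C\cap(O_f(x)\times O_g(y))|$ is bounded independently of $x,y\in\mathbb P^1(K)$.*

When $C$ is the diagonal, Theorem C says that a single identity $f^N\circ P=g^N\circ Q$ in rational functions forces a common iterate. In particular, non-special $f$ and $g$ have a common iterate whenever every iterate of $g$ is a left factor of an iterate of $f$. This was also predicted in [P2, §4].

The hypothesis that $f$ is non-special cannot be dropped. For Theorem B take $z^{6^n}=z^{2^n}\circ z^{3^n}$. For Theorem C take $z^2$, $z^3$ and the diagonal.

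If the degrees in Theorem A are powers of one integer, a comparison of heights reduces the theorem to the one-parameter statement of [Zh], and we do not claim that case as new. The reduction is unavailable for multiplicatively independent degrees, such as $6$ and $12$. Our proofs do not use [XYZ] or [Zh].

### Method

We follow the strategy of Pakovich's paper [P1], which controls the intermediate fields of $\mathbb C(z)/\mathbb C(f^n)$ and applies this control to curves in $\mathbb P^1\times\mathbb P^1$. The basic device there [P1, Lemma 2.1 and Theorem 1.3] is to take the compositum of a right factor with a lower iterate and use the inequality
$$[LB:LA]\le[B:A]\tag{1}$$
for subfields $A\subset B$ and $L$ of a common field. We apply it along infinite towers (§4), and to reduce Theorem B to right factors of bounded degree (§6).

Genericity and tameness are replaced by a lower bound for the degrees of the components of $f^k(x)=f^k(y)$ (§3). We derive it from Levin's theorem on symmetries of Julia sets. Section 4 adapts the orbifold analysis of [P3]. The final pigeonhole argument of §5 and the use of Faltings' theorem are modelled on [P2].

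## 2. Preliminaries

We use the following standard facts about a function $f$ of degree $d\ge2$; see [Mi] and [DH, §9].

**(S1)** $f$ is special if and only if $f\circ\pi=\pi\circ\alpha$, where $\alpha$ is an endomorphism of a group $G$ that is $\mathbb G_m$ or an elliptic curve, and $\pi:G\to\mathbb P^1$ is a nonconstant morphism. The points outside $\pi(G)$ are then periodic. In particular, if $X\circ h=f\circ X$ with $X$ rational and $h$ special, then $f$ is special.

**(S2)** $f$ is special if and only if there is $\nu:\mathbb P^1\to\{1,2,\dots,\infty\}$, equal to $1$ off a finite set, with $\nu(f(z))=\nu(z)\deg_zf$ for all $z$. Such a $\nu$ differs from $1$ at no more than four points, with values in $\{2,3,4,6,\infty\}$. Hence the special maps form a constructible subset of $\mathrm{Rat}_d$.

**(S3)** For each $r\ge1$, $f$ is special if and only if $f^r$ is.

A point is *exceptional* if its backward orbit is finite. A non-special map has at most one exceptional point $w$, and then $f^{-1}(w)=\{w\}$. If $w$ is not exceptional, then $|f^{-k}(w)|\to\infty$.

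Let $J$ be the Julia set of $f$ and $\mu$ its measure of maximal entropy, so that $f^{-1}(J)=J$ and $f^*\mu=d\mu$. We use Levin's theorem [Le] in the following form, which is a special case of [DFG, Corollary 2.4].

**Theorem 2.1.** *Let $f$ be non-special and let $W$ be an open disc meeting $J$. Only finitely many holomorphic maps $\sigma:W\to\mathbb P^1$ satisfy $\sigma^{-1}(J)=J\cap W$ and $\sigma^*\mu=\mu|_W$.*

Uniformity will come from the following observation.

**Lemma 2.2.** *A decreasing sequence of nonempty constructible subsets $Z_n$ of a complex variety has nonempty intersection.*

*Proof.* The Zariski closures of the $Z_n$ stabilize at some $Z\ne\emptyset$. Every $Z_n$ contains a dense Zariski open subset of $Z$. Apply Baire's theorem. ∎

## 3. Right factors of iterates

In this section $f$ is non-special of degree $d$. Put $F=(f,f)$ and let $\Delta$ be the diagonal.

A curve $\Gamma$ has *level* $k$ if $k\ge0$ is the least integer with $F^k(\Gamma)=\Delta$. The curves of level at most $k$ are the components of $f^k(x)=f^k(y)$. The two projections of such a curve have the same degree, and these degrees add up to $d^k$ over all curves of level at most $k$.

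**Proposition 3.1.** *There is $c=c(f)>0$ such that every curve of level $k$ has degree at least $c\,d^k$.*

*Proof.* Choose a disc $W$ that meets $J$ and contains no critical value of $f^3$. Let $\Sigma$ be the set of holomorphic maps $\sigma:W\to\mathbb P^1$ such that $f^n\circ\sigma=f^n$ for some $n$. Each $\sigma\in\Sigma$ satisfies the conditions of Theorem 2.1, so $\Sigma$ is finite. Fix $n_0$ with
$$f^{n_0}\circ\sigma=f^{n_0}\qquad\text{for all }\sigma\in\Sigma.$$

We next count inverse branches, as in [FLM, Ly]. Let $b_j$ be the number of holomorphic maps $\varphi:W\to\mathbb P^1$ with $f^j\circ\varphi=\mathrm{id}$. For fixed $j$, their images are pairwise disjoint topological discs. At most $2d-2$ of these contain a critical value of $f$, so $b_{j+1}\ge d(b_j-2d+2)$. Since $b_j=d^j$ for $j\le3$, we obtain for all $j$
$$\frac{b_j}{d^j}\ge1-(2d-2)\sum_{i\ge3}d^{-i}=1-\frac2{d^2}\ge\frac12 .$$

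Let $\Gamma$ have level $k$ and degree $\delta$. Let $X,Y:\widetilde\Gamma\to\mathbb P^1$ be the projections from its normalization. The genus of $\Gamma$ is at most $(\delta-1)^2$, so the Riemann–Hurwitz formula gives
$$\sum_{P\in\widetilde\Gamma}(\deg_PX-1)\le2\delta(\delta-1)<2\delta^2.\tag{2}$$

Let $j$ be least with $d^j\ge8\delta$. Then $b_j\ge4\delta$ and $d^j<8d\delta$. We claim that $X$ has a holomorphic section over one of the $b_j$ discs $\varphi(W)$.

Suppose not. Then every connected component of $X^{-1}(\varphi(W))$ has some degree $m\ge2$ over $\varphi(W)$. Its Euler characteristic is at most $1$, so it carries ramification at least $m-1\ge m/2$. Thus each of the discs contributes at least $\delta/2$ to the sum in (2). The total is at least $2\delta^2$, a contradiction.

Let $s$ be a section over $\varphi(W)$, and put $\sigma=f^j\circ Y\circ s\circ\varphi$. Since $f^k\circ Y=f^k\circ X$,
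$$f^k\circ\sigma=f^{j+k}\circ\varphi=f^k ,$$
so $\sigma\in\Sigma$. Hence
$$f^{n_0+j}\circ Y\circ s\circ\varphi=f^{n_0}=f^{n_0+j}\circ X\circ s\circ\varphi .$$
By the identity theorem, $f^{n_0+j}\circ Y=f^{n_0+j}\circ X$ on $\widetilde\Gamma$. Therefore $k\le n_0+j$, and $d^k<8d^{n_0+1}\delta$. ∎

Call a rational function $V$ an *$f$-factor* if $f^n\in\mathbb C(V)$ for some $n$. Call it *primitive* if moreover $V\notin\mathbb C(f)$. Recall that $P\in\mathbb C(Q)$ if and only if $P$ is constant on the fibres of $Q$.

**Proposition 3.2.** *There is $N_f$ such that $f^{N_f}\in\mathbb C(V)$ for every primitive $f$-factor $V$.*

*Proof.* For $k\ge1$, the curves of level $k+1$ are exactly the components of the sets $F^{-1}(\Gamma)$ with $\Gamma$ of level $k$. So the number of curves of level $k$ is nondecreasing for $k\ge1$. By Proposition 3.1 it is at most $1/c$. Hence there is $N_f\ge1$ such that $F^{-1}(\Gamma)$ is irreducible whenever $\Gamma$ has level at least $N_f$.

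Let $V$ be an $f$-factor. Every component $\Gamma$ of $V(x)=V(y)$ has a level. Suppose that one has level greater than $N_f$, so that $\Gamma=F^{-1}(F(\Gamma))$. Given $x,x'$ with $f(x)=f(x')$, choose $y$ with $(x,y)\in\Gamma$. Then $(x',y)\in\Gamma$ too, so $V(x)=V(y)=V(x')$. Thus $V\in\mathbb C(f)$.

For primitive $V$, all the levels are therefore at most $N_f$. So $f^{N_f}$ is constant on the fibres of $V$. ∎

Fix an algebraic closure $\mathbb K$ of $\mathbb C(z)$. For a function $h$ of degree at least two, an *$h$-tower* is a sequence $t_0,t_1,\dots$ in $\mathbb K\setminus\mathbb C$ with $h(t_{i+1})=t_i$. Its *field* is $\bigcup_i\mathbb C(t_i)$. The rule $t_i\mapsto t_{i+1}$ defines a $\mathbb C$-automorphism of this field, called the *shift*.

**Corollary 3.3.** *Let $h$ be non-special, let $(t_i)$ be an $h$-tower with field $\Omega$, and put $T_i=\mathbb C(t_i)$. Every finite extension $L$ of $T_0$ inside $\Omega$ satisfies*
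$$T_i\subset L\subset T_{i+N_h}\qquad\text{for some }i\ge0 .$$
*In particular, only finitely many such $L$ have degree over $T_0$ below a given bound.*

*Proof.* Let $n$ be least with $L\subset T_n$. If $n\le N_h$, take $i=0$. Otherwise Lüroth's theorem gives $L=\mathbb C(V(t_n))$ for an $h$-factor $V$. It is primitive because $L\not\subset T_{n-1}$. By Proposition 3.2, $T_{n-N_h}\subset L$.

A bound on $[L:T_0]$ bounds $i$, and a finite separable extension has finitely many intermediate fields. ∎

## 4. Finite extensions of a tower

Let $f$ be any function of degree $d\ge2$. Let $(x_i)$ be an $f$-tower and put $F_i=\mathbb C(x_i)$.

Call a finite extension $E\subset\mathbb K$ of $F_0$ *admissible* if all the fields $E_i=EF_i$ have genus at most one. By (1), the degrees $[E_i:F_i]$ are nonincreasing. Let $e=e(E)$ be their eventual value.

**Lemma 4.1.** *Let $E$ be admissible. There are $i_0\ge0$ and $r\ge1$ such that the compact Riemann surface $S$ of $E_{i_0}$ carries maps $X:S\to\mathbb P^1$ of degree $e$ and $h:S\to S$ of degree $d^r$ with*
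$$X\circ h=f^r\circ X.$$
*If $S\cong\mathbb P^1$, then $\bigcup_iE_i$ is the field of an $h$-tower $(t_k)$ with $\mathbb C(t_k)=E_{i_0+rk}$. The shift of this tower sends $x_i$ to $x_{i+r}$ for every $i\ge0$.*

*Proof.* Let $X_i:S_i\to\mathbb P^1$ be the branched cover corresponding to $E_i/F_i$. Consider only those $i$ for which $\deg X_i=e$. For these, $E_{i+k}=E_i\otimes_{F_i}F_{i+k}$. So the fibre product of $X_i$ and $f^k$ is irreducible, and $X_{i+k}$ is the normalized pullback of $X_i$ by $f^k$.

Let $\nu_i(w)$ be the order of the local monodromy of $X_i$ at $w$. The local monodromy of $X_{i+k}$ at $z$ is the $(\deg_zf^k)$-th power of that of $X_i$ at $f^k(z)$. Hence
$$\nu_{i+k}(z)=\frac{\nu_i(f^k(z))}{\gcd\bigl(\nu_i(f^k(z)),\deg_zf^k\bigr)}.\tag{3}$$

By Riemann–Hurwitz, each $X_i$ has at most $2e$ branch points. Fix $k$ with $d^k>2e$. If a branch point of $X_i$ were not a critical value of $f^k$, its $d^k$ preimages would all be branch points of $X_{i+k}$, which is impossible.

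So all the $X_i$ are branched within one finite set, and they fall into finitely many isomorphism classes of covers. The class of $X_i$ determines that of $X_{i+1}$. Therefore there are $i_0,r$ with $X_{i+r}\cong X_i$ for all $i\ge i_0$.

Identify $X_{i_0}$ and $X_{i_0+r}$ with one cover $X:S\to\mathbb P^1$. The natural map $S_{i_0+r}\to S_{i_0}$ becomes a map $h:S\to S$. Moreover, $(h,X)$ is birational from $S$ onto the irreducible curve $\{(t,x):X(t)=f^r(x)\}$.

Suppose $S=\mathbb P^1$. Let $t_0$ be the corresponding generator of $E_{i_0}$, so that $X(t_0)=x_{i_0}$. Given $t_k$ with $X(t_k)=x_{i_0+rk}$, the pair $(t_k,x_{i_0+r(k+1)})$ is a generic point of the curve above. Hence there is $t_{k+1}\in\mathbb K$ with
$$h(t_{k+1})=t_k,\qquad X(t_{k+1})=x_{i_0+r(k+1)},\qquad\mathbb C(t_{k+1})=\mathbb C(t_k,x_{i_0+r(k+1)}).$$
By induction, $\mathbb C(t_k)=E_{i_0+rk}$. The shift sends $x_{i_0+rk}$ to $x_{i_0+r(k+1)}$ for all $k$. Applying iterates of $f$, we see that it sends every $x_i$ to $x_{i+r}$. ∎

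**Lemma 4.2.** *Let $f$ be non-special. Then in Lemma 4.1 we have $S\cong\mathbb P^1$, and $h$ is non-special. Moreover, $e(E)$ is bounded by a constant depending only on $f$.*

*Proof.* If $S$ had genus one, then $h$ would have a fixed point and would be an endomorphism of an elliptic curve. So the first two assertions follow from (S1) and (S3).

For $\nu:\mathbb P^1\to\{1,2,\dots,\infty\}$ equal to $1$ off a finite set, put $\chi(\nu)=2-\sum_z(1-1/\nu(z))$. The Riemann–Hurwitz formula for $f^r$ gives
$$(d^r-1)\chi(\nu)=\sum_z\left(\frac{\deg_zf^r}{\nu(f^r(z))}-\frac1{\nu(z)}\right).\tag{4}$$

Take $\nu=\nu_i=\nu_{i+r}$ with $i\ge i_0$. By (3), every term on the right is nonnegative. If all were zero, $f$ would be special by (S2) and (S3). So $\chi(\nu_i)>0$, and $X_i$ has at most three branch points. Since $d^2>3$, the argument in Lemma 4.1 shows that they are critical values of $f^2$.

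Choose $k$, depending only on $f$, such that every non-exceptional critical value of $f^2$ has at least four preimages under $f^k$. We show that $e\le\max(60,2d^k)$.

Assume the contrary, and put $\nu=\nu_{i_0}$. The monodromy group of $X$ is transitive of degree $e$ and is generated by local monodromies with product $1$. Since $\chi(\nu)>0$, their orders are
$$(n,n),\quad(2,2,n),\quad(2,3,3),\quad(2,3,4)\quad\text{or}\quad(2,3,5).$$
The group then has order at most $n$, $2n$, $12$, $24$ or $60$, respectively. So one of the first two cases holds, with $n>d^k$.

Let $\nu(w)=n$. By (3), every point of $f^{-k}(w)$ is a branch point of $X_{i_0+k}$. So $|f^{-k}(w)|\le3$, and $w$ is exceptional. As $f$ has at most one exceptional point, the orders are $(2,2,n)$ and $f^{-1}(w)=\{w\}$.

Define $\nu'$ by changing the value of $\nu$ at $w$ to $\infty$. Then $\chi(\nu')=0$. In (4) for $\nu'$, the term at $w$ is zero. The other terms are the same as for $\nu$, hence nonnegative, so they all vanish. By (S2) and (S3), $f$ is special, a contradiction. ∎

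## 5. Curves whose preimages have bounded genus

**Proposition 5.1.** *Let $f,g$ have degree at least two, with $f$ non-special. Let $C\subset\mathbb P^1\times\mathbb P^1$ be a curve and let $\gamma\ge0$. Suppose that $(f^k,g^k)^{-1}(C)$ has a component of genus at most $\gamma$ for every $k$. Then $(f^a,g^b)(C)=C$ for some $a,b\ge1$.*

*Proof.* **Step 1: two towers.** Genus does not increase under taking images. By König's lemma, there are curves $C_0=C,C_1,C_2,\dots$ of genus at most $\gamma$ with $(f,g)(C_{k+1})=C_k$. Choose compatible generic points $(x_k,y_k)\in C_k(\mathbb K)$. Then $(x_k)$ is an $f$-tower and $(y_k)$ is a $g$-tower.

For fixed $k$, the degree of $\mathbb C(x_l,y_l)$ over $\mathbb C(x_k,y_k)$ tends to infinity with $l$, because $[\mathbb C(x_l):\mathbb C(x_k)]$ does. The genera are bounded, so Riemann–Hurwitz forces every $C_k$ to have genus at most one. Hence all the fields $\mathbb C(x_i,y_j)$ have genus at most one. Let $\Omega$ be their union.

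**Step 2: a shift of $\Omega$ that moves the $x_i$.** Let $F_\infty=\bigcup_i\mathbb C(x_i)$. For every $j$, the field $\mathbb C(x_0,y_j)$ is admissible for the tower $(x_i)$. By Lemma 4.2 and (1), the degrees $[F_\infty(y_j):F_\infty]$ are bounded independently of $j$. The fields $F_\infty(y_j)$ increase with $j$, so $\Omega=F_\infty(y_{j_0})$ for some $j_0$.

Apply Lemmas 4.1 and 4.2 to $E=\mathbb C(x_0,y_{j_0})$. They show that $\Omega$ is the field of an $h$-tower $(t_i)$ with $h$ non-special. Its shift $\tau$ satisfies, for some $r\ge1$,
$$\tau(x_i)=x_{i+r}\qquad(i\ge0).\tag{5}$$
Put $T_i=\mathbb C(t_i)$.

**Step 3: a shift of $\Omega$ that moves the $y_j$.** Put $L_j=\mathbb C(t_0,y_j)\subset\Omega$. Since $[L_j:T_0]\to\infty$, Corollary 3.3 shows that each $T_i$ lies in some $L_j$. Hence $\bigcup_jL_j=\Omega$. Each $L_j$ lies in some $T_n$, so it has genus zero.

Thus $L_0$ is admissible for the $g$-tower $(y_j)$, and Lemma 4.1 applies with $S\cong\mathbb P^1$. So $\Omega$ is the field of a $u$-tower $(s_k)$ for some $u$ of degree at least two. Its shift $\rho$ satisfies, for some $q\ge1$,
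$$\rho(y_j)=y_{j+q}\qquad(j\ge0).\tag{6}$$
Put $R_k=\mathbb C(s_k)$. The field $R_0$ is one of the $L_j$, so it contains $t_0$ and $y_0$.

Choose $n,p$ with $R_0\subset T_n\subset T_{n+2}\subset R_p$. Then $u^p=P\circ h^2\circ Q$ for some rational functions $P,Q$. The function $h^2$ has at least three critical points. Otherwise the critical set of $h$ would consist of two points and contain its own preimage, so $h$ would have two exceptional points. Hence $u^p$ has at least three critical points.

**Step 4: comparing the shifts.** By Corollary 3.3 there are integers $i_k\to\infty$ with
$$T_{i_k}\subset R_k\subset T_{i_k+N_h}.$$
Consider the automorphisms $\theta_k=\tau^{-i_k}\rho^k$ of $\Omega$. They satisfy
$$T_0\subset\theta_k(R_0)\subset\theta_k(R_p),\qquad[\theta_k(R_p):T_0]\le(\deg h)^{N_h}(\deg u)^p .$$
By the last assertion of Corollary 3.3, the pair of fields $(\theta_k(R_0),\theta_k(R_p))$ is the same for all $k$ in some infinite set $I$.

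Fix $k_0\in I$. For $k\in I$, the automorphism $\theta_{k_0}^{-1}\theta_k$ preserves both $R_0$ and $R_p$. It therefore sends $s_0$ to $\alpha_k(s_0)$ and $s_p$ to $\beta_k(s_p)$, where $\alpha_k,\beta_k$ are Möbius transformations. From $s_0=u^p(s_p)$ we get
$$\alpha_k\circ u^p=u^p\circ\beta_k .$$
So $\beta_k$ permutes the critical points of $u^p$. There are at least three of these, so only finitely many $\beta_k$ occur. Since $y_0\in R_p$, the elements $\theta_k(y_0)$ with $k\in I$ take only finitely many values.

Choose $k<l$ in $I$ with $\theta_k(y_0)=\theta_l(y_0)$ and $m=i_l-i_k>0$. By (6), $\tau^m(y_{qk})=y_{ql}$. Applying $g^{qk}$ to this equality, and using (5) for $x_0$, we obtain
$$\tau^m(x_0)=x_a,\qquad\tau^m(y_0)=y_b,\qquad\text{where } a=rm,\ \ b=q(l-k).$$
Since $\tau$ fixes $\mathbb C$, the point $(x_a,y_b)$ is also a generic point of $C$. Its image under $(f^a,g^b)$ is $(x_0,y_0)$. Hence $(f^a,g^b)(C)=C$. ∎

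## 6. Uniformity

### Proof of Theorem C

There are finitely many possibilities for $\deg f$, $\deg g$ and the bidegree of $C$, so we may fix them. The triples $(f,g,C)$ then form a complex variety. Let $Z_N$ be the set of triples such that:

1. $f$ is non-special;
2. $(f^N,g^N)(C')=C$ for some curve $C'$ of genus at most $D$;
3. $(f^a,g^b)(C)\ne C$ for all $1\le a,b\le N$.

In condition 2, the bidegree of $C'$ is bounded in terms of $N$ and $D$. The curves of given bidegree and of genus at most $D$ form a constructible set, because a family of curves has a simultaneous normalization over a stratification of its base. By (S2) and Chevalley's theorem, $Z_N$ is constructible.

Replacing $C'$ by $(f,g)(C')$ shows that $Z_{N+1}\subset Z_N$. Proposition 5.1 gives $\bigcap_NZ_N=\emptyset$. By Lemma 2.2, $Z_N$ is empty for all large $N$. ∎

### Proof of Theorem B

Throughout, $f$ is non-special of degree $d$.

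**Step 1.** *For each $M$ there is $n=n(d,M)$ such that $f^n\in\mathbb C(V)$ for every $f$-factor $V$ of degree at most $M$.*

Take $n=N(\max(d,M^2))$ from Theorem C. Let $\Gamma$ be a component of $V(x)=V(y)$, and suppose that it has level $k>n$. Its genus is at most $M^2$. The curve $\Gamma_1=F^{k-1}(\Gamma)$ has level one, hence degree at most $d$. The curve $F^{k-1-n}(\Gamma)$ is a component of $F^{-n}(\Gamma_1)$ of genus at most $M^2$.

By Theorem C, $(f^a,f^b)(\Gamma_1)=\Gamma_1$ for some $a,b\ge1$. The two projections show that this self-map of $\Gamma_1$ has degree both $d^a$ and $d^b$, so $a=b$. But $F^a(\Gamma_1)=\Delta\ne\Gamma_1$, a contradiction. Thus all components of $V(x)=V(y)$ have level at most $n$, which proves Step 1.

**Step 2.** *The degrees of primitive $f$-factors are bounded in terms of $d$.*

For $M\ge1$, let $Y_M\subset\mathrm{Rat}_d$ be the set of non-special $f$ having a primitive $f$-factor of degree greater than $M$. Given such a factor $V$, we use the composita of [P1]. By Lüroth's theorem, write
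$$\mathbb C(V,f^k)=\mathbb C(V_k),\qquad k\ge0 .$$
Each $V_k$ is an $f$-factor, and it is primitive because $V\in\mathbb C(V_k)$. We have $\deg V_0=1$, and $\deg V_k=\deg V$ for large $k$. By (1), $\deg V_{k+1}\le d\deg V_k$. So some $V_k$ has degree in the interval $(M,dM]$.

By Step 1, a non-special $f$ therefore lies in $Y_M$ if and only if $f^{n(d,dM)}$ has a right factor that has degree in $(M,dM]$ and does not belong to $\mathbb C(f)$. By Chevalley's theorem, $Y_M$ is constructible.

The sets $Y_M$ decrease, and their intersection is empty by Proposition 3.2. By Lemma 2.2, $Y_M=\emptyset$ for some $M=M(d)$.

**Step 3.** Put $N=n(d,M(d))$. Then every primitive $f$-factor is a right factor of $f^N$.

Let $f^n=U\circ V$ with $n\ge N$. Write $V=W\circ f^j$ with $j$ maximal. Then $f^{n-j}=U\circ W$, and $W$ is a primitive $f$-factor.

* If $n-j>N$, write $f^N=U'\circ W$. Then $U=f^{n-j-N}\circ U'$, and we take $V'=W$.
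* If $n-j\le N$, take $U'=U$ and $V'=W\circ f^{N-n+j}$. Then $U'\circ V'=f^N$ and $V=V'\circ f^{n-N}$. ∎

## 7. Rational points and orbits

We use three Diophantine theorems.

* **Faltings' theorem** [Fa]. A curve of genus at least two over a finitely generated field $K$ of characteristic zero has finitely many $K$-points.
* **Mordell–Lang for curves** [Vo]. If an irreducible curve in a complex semiabelian variety contains infinitely many points of a finitely generated subgroup, then it is a coset of an algebraic subgroup.
* **The unit equation** [La]. For $A,B\in\mathbb C^*$, the equation $Au+Bv=1$ has finitely many solutions with $u,v$ in a given finitely generated subgroup of $\mathbb C^*$.

### Proof of Corollary D

By Theorem C, every component of $(f^N,g^N)^{-1}(C)$ has genus at least two. Apply Faltings' theorem over a finitely generated extension of $K$ over which all these components are defined. It shows that the displayed intersection is finite, say of cardinality $M$.

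Let $x,y\in\mathbb P^1(K)$. A point $(f^m(x),g^n(y))\in C$ with $m,n\ge N$ belongs to this finite set. The remaining points lie on $N$ vertical and $N$ horizontal lines, each of which meets $C$ in at most $D$ points. So there are at most $M+2ND$ points in all. ∎

### Proof of Theorem A for $n=2$

Let $C$ contain infinitely many points of $O_f(x)\times O_g(y)$. The projections of $C$ have finite fibres, so neither $x$ nor $y$ is preperiodic.

If one of $f,g$ is non-special, we may assume it is $f$. The conclusion then follows from Corollary D, with $K$ a finitely generated field of definition of $f,g,x,y$.

Suppose that both are special. Let $(G_i,\alpha_i,\pi_i)$, $i=1,2$, be given by (S1) for $f$ and $g$, and write the groups additively. Then $x=\pi_1(\xi)$ and $y=\pi_2(\eta)$ for non-torsion points $\xi,\eta$.

The points $(\alpha_1^m\xi,\alpha_2^n\eta)$ lie in a finitely generated subgroup of $G_1\times G_2$, because each $\mathrm{End}(G_i)$ is a finitely generated abelian group. Some component $\widetilde C$ of $(\pi_1,\pi_2)^{-1}(C)$ contains infinitely many of them. So $\widetilde C$ is a coset of a connected one-dimensional subgroup $H$, which is neither of the two factors.

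The quotient map onto $G=(G_1\times G_2)/H$ has the form $(v_1,v_2)\mapsto q_1(v_1)+q_2(v_2)$, where the $q_i:G_i\to G$ are isogenies. Embed the field $k=\mathrm{End}(G)\otimes\mathbb Q$ in $\mathbb C$ by its action on the Lie algebra. Then $\lambda_i=q_i\alpha_iq_i^{-1}\in k$ is the scalar by which $\alpha_i$ acts on $\mathrm{Lie}(G_i)$, and $|\lambda_i|>1$.

Let $\xi',\eta',c$ be the images of $q_1(\xi)$, $q_2(\eta)$ and the coset $\widetilde C$ in the $k$-vector space $G(\mathbb C)\otimes\mathbb Q$. Then $\xi',\eta'\ne0$, and
$$\lambda_1^m\xi'+\lambda_2^n\eta'=c$$
for the infinitely many pairs $(m,n)$ with $(\alpha_1^m\xi,\alpha_2^n\eta)\in\widetilde C$. If $c\ne0$, apply a $k$-linear functional that vanishes on none of $\xi',\eta',c$. This gives a unit equation with infinitely many solutions, which is impossible. So $c=0$.

Each value of $m$ or of $n$ occurs in only finitely many of these pairs. So two of them have the form $(m,n)$ and $(m+a,n+b)$ with $a,b\ge1$. Comparing their equations gives $\lambda_1^a=\lambda_2^b$.

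Thus $(\alpha_1^a,\alpha_2^b)$ acts as a scalar on the Lie algebra of $G_1\times G_2$, and so it maps $H$ onto $H$. It also maps a point of $\widetilde C$ to a point of $\widetilde C$, so it maps $\widetilde C$ onto itself. Therefore $(f^a,g^b)(C)=C$.

When $C$ is the diagonal, this equality says that $f^a=g^b$. This proves the first assertion of Theorem A. ∎

### Proof of Theorem A for general $n$

The case $n=1$ is trivial, so let $n\ge3$. As before, no $z_i$ is preperiodic. For $i\ge2$, let $C_i$ be the projection of $C$ to the coordinates $1$ and $i$. By the case $n=2$, after passing to a common multiple in the first coordinate, there is a vector $\mathbf a=(a_1,\dots,a_n)$ of positive integers with
$$(f_1^{a_1},f_i^{a_i})(C_i)=C_i\qquad(2\le i\le n).$$

Put $\Phi=(f_1^{a_1},\dots,f_n^{a_n})$ and
$$Z=\{(w_1,\dots,w_n):(w_1,w_i)\in C_i\text{ for all }i\ge2\}.$$
Then $C\subset Z$ and $\Phi(Z)\subset Z$. The fibres of $Z$ over the first coordinate have at most $B$ points, for some $B$. In particular, $\dim Z=1$.

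Let $R$ be the set of $\mathbf m\in\mathbb Z_{\ge0}^n$ with $(f_1^{m_1}(z_1),\dots,f_n^{m_n}(z_n))\in Z$. Then $R+\mathbf a\subset R$, and at most $B$ elements of $R$ have a given first coordinate. Any finitely many elements of $R$ can be translated by nonnegative multiples of $\mathbf a$ so that their first coordinates lie among $a_1$ consecutive integers. Hence $R$ meets at most $a_1B$ cosets of $\mathbb Z\mathbf a$.

It follows that $C$ contains infinitely many points of the $\Phi$-orbit of a single point $w\in Z$. The Zariski closure $W$ of this orbit has dimension one, and $C$ is a component of it. Since $W=\{w\}\cup\Phi(W)$, the map $\Phi$ permutes the one-dimensional components of $W$. So $\Phi^r(C)=C$ for some $r\ge1$. ∎
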